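\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd,enumerate}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypo}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{reminder}[theorem]{Reminder}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{illustration}[theorem]{Illustration}
\newenvironment{roenum}{\begin{enumerate}[\upshape (i)]}{\end{enumerate}}

\newcommand{\D}{\mathbf{D}}
\newcommand{\Dqc}{\mathbf{D}_{\mathbf{qc}}}
\newcommand{\dcoh}{\mathbf{D}^b_{\mathrm{coh}}}
\newcommand{\dperf}[1]{\mathbf{D}^{\mathrm{perf}}(#1)}
\newcommand{\gen}[2]{\langle #1\rangle_{#2}}
\newcommand{\Gen}[2]{\overline{\langle #1\rangle}_{#2}}
\newcommand{\spec}[1]{\mathrm{Spec}(#1)}
\newcommand{\co}{\mathscr{O}}
\newcommand{\cs}{\mathscr{S}}
\newcommand{\ct}{\mathscr{T}}
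\newcommand{\cj}{\mathscr{J}}
\newcommand{\cl}{\mathscr{L}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\T}{\Sigma}
\newcommand{\la}{\longrightarrow}
\newcommand{\oo}{\otimes}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title[A short proof of strong generation]
{A short proof of strong generation for $\dperf X$ and $\dcoh(X)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give short proofs of Neeman's two theorems on strong generation: the one
about $\dperf X$, conjectured by Bondal and Van den Bergh, and the one about
$\dcoh(X)$. The approximation theory in the original argument is replaced by
one observation. The telescope complex of a function $f$ is linear in $f$,
and for this reason it extends from an affine open set to the whole scheme as
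a single cone on coproducts of two perfect complexes.

Separatedness plays no role. For any quasicompact, quasiseparated scheme $X$
we find that $\dperf X$ has a strong generator exactly when $X$ is covered by
spectra of rings of finite weak global dimension.
\end{abstract}

\subjclass[2020]{Primary 14F08, secondary 18G80, 18G20}
\keywords{Derived categories, strong generators, telescope complex}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}\label{Sintro}

This article is about building every object of a triangulated category out of
a single one, with a bounded number of cones. The language comes from Bondal
and Van den Bergh~\cite[\S2.2]{BVdB}.

\begin{reminder}\label{Rdef}
Fix an object $G$ of a triangulated category $\ct$. Put $\gen G0=\{0\}$, and
let $\gen G1$ be the closure of $G$ under suspensions (positive and negative),
finite coproducts and direct summands. The objects of $\gen G{n+1}$ are the
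direct summands of the middle terms of triangles $E'\la E\la E''\la$ with
$E'\in\gen G1$ and $E''\in\gen Gn$. If $\ct=\gen Gn$ for some $n$, one says
that $G$ is a \emph{strong generator} and that $\ct$ is \emph{regular}.

When $\ct$ has coproducts we can repeat the construction with arbitrary
coproducts in place of finite ones. The result is written $\Gen Gn$.
\end{reminder}

Regularity is the key hypothesis in the representability theorems of
\cite{BVdB,Rouquier}, so one wants to know which schemes have it. Here is the
answer for perfect complexes.

\begin{theorem}\label{Tperf}
For a quasicompact, quasiseparated scheme $X$ the following are equivalent.
\begin{roenum}
\item The category $\dperf X$ is regular.
\item $X$ is a union of affine open sets $\spec{R_i}$, where every $R_i$ has
finite weak global dimension.
\end{roenum}
In particular $\dperf X$ is regular if the $R_i$ can be chosen of finite
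global dimension, and for noetherian $X$ the converse holds too.
\end{theorem}

\begin{remark}\label{Rcompare}
The last sentence follows from the equivalence because weak global dimension
is at most global dimension, with equality for noetherian rings.

Neeman's theorem \cite[Theorem~0.5]{Neeman21} is stated for separated $X$, and
with global dimension in (ii). Its substantial direction,
(ii)$\Longrightarrow$(i), is contained in Theorem~\ref{Tperf}. The other
direction is false as printed. Stevenson~\cite{Stevenson} pointed out that an
absolutely flat ring $R$ has $\dperf R=\gen R1$, although its global dimension
may be infinite. Thus the word ``weak'' is forced on us once we leave the
noetherian world.
\end{remark}

\begin{remark}\label{Rhistory}
Let us review what was known. The affine case is due to Kelly~\cite{Kelly} for
global dimension, see also Christensen~\cite{Christensen}, and to Hovey and
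Lockridge~\cite{HL} for weak global dimension. Bondal and Van den
Bergh~\cite[Theorem~3.1.4]{BVdB} dealt with smooth schemes over a field, and
suggested that regularity should suffice. Over a field this was confirmed by
Rouquier~\cite{Rouquier} and Orlov~\cite{Orlov}, and for general separated
schemes by Neeman~\cite{Neeman21}. Stevenson~\cite{Stevenson} adapted Neeman's
argument to obtain Theorem~\ref{Tperf} for separated, coherent schemes.

In \cite[Remark~0.22(i)]{Neeman21} it is asked whether quasiseparatedness is
enough. Jatoba~\cite{Jatoba} treated the schemes which admit a separator. We
know of no earlier proof of the general case.
\end{remark}

The second theorem is about singular schemes, and needs a supply of regular
ones mapping to them.

\begin{hypo}\label{Halt}
The scheme $X$ is noetherian, and for every integral closed subscheme
$Z\subset X$ there is a proper surjection $Y\la Z$ with $Y$ regular and finite
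dimensional.
\end{hypo}

\begin{theorem}\label{Tcoh}
Under Hypothesis~\ref{Halt} the category $\dcoh(X)$ has a strong generator.
\end{theorem}

This contains \cite[Theorem~0.15]{Neeman21}, where in addition $X$ is
separated and the maps $Y\la Z$ are generically finite. By de
Jong~\cite{deJong96,deJong97} the hypothesis holds if $X$ is separated and of
finite type over an excellent noetherian scheme of dimension $\leq2$.
Aoki~\cite{Aoki} has since used Gabber's weak local uniformization to handle
all separated, finite dimensional, quasiexcellent noetherian schemes. In
Remark~\ref{RAoki} we will see that separatedness can be dropped there as well.

Now for the proofs. In both theorems the difficulty is to pass from affine open
sets to $X$, because pushing forward along an open immersion $j$ destroys
perfection. Neeman's remedy is \cite[Theorem~6.2]{Neeman21}, which places
$\R j_*$ of a perfect complex in some $\Gen Gn$ with $G$ perfect. He derives it
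from an approximation theorem for all bounded-above complexes. That theorem is
proved for quasiprojective schemes by a computation on $\mathbb P^n$, and then
for separated schemes of finite type by Chow's lemma and noetherian induction;
absolute noetherian approximation finally brings it to bear on $j$. The later
treatments \cite{Jatoba,Lank,Stevenson,DLM} rework the formal part of the
argument, but they quote \cite[Theorem~6.2]{Neeman21}.

We use none of this. Instead we give a direct proof of the following, which
involves no regularity or finiteness assumption.

\begin{theorem}\label{Tglue}
Let $X$ be a quasicompact, quasiseparated scheme, covered by affine open sets
$U_1,\ldots,U_r$. There are a perfect complex $P$ and an integer $c>0$ such
that, for all $F,G\in\Dqc(X)$ and all $n>0$,
\[
\Big\{F|_{U_i}\in\Gen{G|_{U_i}}n\text{ for every }i\Big\}
\quad\Longrightarrow\quad
\Big\{F\in\Gen{P\oo G}{cn}\Big\}.
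\]
\end{theorem}

\begin{illustration}\label{Iidea}
The idea can be seen in a special case. Let $U=\spec R$ be open in $X$. Suppose
$f\in R$ is a ratio $t/s$ of global sections of a line bundle $\cl$, with $s$
nowhere zero on $U$. Local cohomology along $f=0$ is assembled from the
complexes $f^m:R\la R$, and we would like to extend all of them to $X$ at
bounded cost. The obvious extension is $t^m:\cl^{-m}\la\co_X$, which leaves us
with infinitely many line bundles to control. But, up to homotopy, another
extension is given by the $m\times m$ matrix
\[
\begin{pmatrix}
t&-s& & \\
 &t&\ddots& \\
 & &\ddots&-s\\
 & & &t
\end{pmatrix}
\ :\ (\cl^{-1})^{\oplus m}\la\co_X^{\oplus m},
\]
and this one lies in $\gen{\cl^{-1}\oplus\co_X}2$ however large $m$ is.

The matrix makes sense with any perfect complex in place of $\cl^{-1}$, and
with that freedom \emph{every} $f\in R$ is a ratio $t/s$. We do lose control of
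what happens outside $U$. This will be harmless: in the case we need, the
unwanted part splits off as a direct summand.
\end{illustration}

\begin{remark}\label{Rcredit}
The new step is the extension just described. Much of what surrounds it is
borrowed. From \cite{Neeman21} we take the strategy of working in $\Dqc(X)$,
the induction on an affine cover, the reduction to the object $Q$ of
Proposition~\ref{Pkey}, and the use of alterations. The telescope complex is
classical, see Greenlees and May~\cite{GM}. Splitting off an object by
disjointness of supports occurs in Jatoba~\cite[\S3]{Jatoba}, where the larger
object is pulled back from a separator. Lemmas~\ref{Laffine} and~\ref{Lsmall}
are known, and are proved here to keep the account complete.
\end{remark}

The article is organized as follows. In \S\ref{Sback} we list the standard
facts we assume, and deal with affine schemes. In \S\ref{Sunb} we reduce
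Theorems~\ref{Tperf} and~\ref{Tcoh} to two statements about $\Dqc(X)$, and in
\S\ref{Salt} we deduce the second of these from the first and
Theorem~\ref{Tglue}. The heart of the matter is \S\ref{Stel}, which can be read
straight after Reminder~\ref{RTT}. The proofs are completed in \S\ref{Send}.

\section{Background}\label{Sback}

Rings are commutative, and tensor products of complexes are derived. The
\emph{fiber} of a morphism is the desuspension of its cone.

\begin{reminder}\label{Rformal}
The following hold in any triangulated category with coproducts. The first is a
consequence of the octahedral axiom, see \cite[\S2.2]{BVdB}. The second follows
from it by induction on $n$, and the third by applying the second twice.
\begin{roenum}
\item $\Gen Gn$ is closed under suspensions, coproducts and direct summands. If
two terms of a triangle lie in $\Gen Gm$ and $\Gen Gn$ respectively, the third
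lies in $\Gen G{m+n}$.
\item If $\Phi$ is a triangulated functor respecting coproducts and
$\Phi(H)\in\Gen Gm$, then $\Phi$ takes $\Gen Hn$ into $\Gen G{mn}$.
\item In $\Dqc(X)$ we have $\Gen Gm\oo\Gen Hn\subset\Gen{G\oo H}{mn}$.
\end{roenum}
The same goes for the $\gen Gn$, with finite coproducts. We also need
homotopy pushouts. Given $a:D\la E$ and $b:D\la B$, let $C$ be the cone of
$(a,b):D\la E\oplus B$. The octahedron on $D\la E\oplus B\la E$ gives a triangle
\begin{equation}\label{Epush}
B\la C\la\Cone(a)\la\T B .
\end{equation}
\end{reminder}

\begin{reminder}\label{Rschemes}
Let all schemes be quasicompact and quasiseparated. We use the following
without further comment; see \cite[\S3]{BVdB} and \cite[\S3.9]{Lipman}. Perfect
complexes are bounded, and are compact in $\Dqc(X)$. There is an equivalence
$\Dqc(\spec R)\cong\D(R)$. For $f:Y\la X$, the functor
$\R f_*:\Dqc(Y)\la\Dqc(X)$ respects coproducts, commutes with restriction to
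open subsets of $X$, and satisfies the projection formula
$\R f_*E\oo F\cong\R f_*(E\oo\LL f^*F)$.

If $X=U\cup V$ with $U,V$ quasicompact and open, and $h,j,\ell$ are the
inclusions of $U$, $V$ and $U\cap V$, then every $F\in\Dqc(X)$ has a
Mayer--Vietoris triangle
\begin{equation}\label{EMV}
F\la\R h_*(F|_U)\oplus\R j_*(F|_V)\la\R\ell_*(F|_{U\cap V})\la\T F .
\end{equation}
\end{reminder}

\begin{reminder}\label{RTT}
Let $U$ be a quasicompact open subset of a quasicompact, quasiseparated scheme
$X$. We need two parts of Thomason's localization theorem, see
\cite[Lemma~5.5.1 and Proposition~5.2.3]{TT}. The same theorem is an input to
\cite{Neeman21}.
\begin{roenum}
\item Every object of $\dperf U$ is a direct summand of the restriction of an
object of $\dperf X$.
\item Let $E,E'\in\dperf X$ and let $f:E|_U\la E'|_U$ be a morphism. There are
morphisms $s:P\la E$ and $t:P\la E'$ in $\dperf X$ such that $s|_U$ is an
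isomorphism and $t|_U=f\circ s|_U$.
\end{roenum}
\end{reminder}

We close the section with the affine case \cite{Kelly,Christensen,HL}. For the
conjecture of Bondal and Van den Bergh, and for Theorem~\ref{Tcoh}, part (i) is
all that is needed.

\begin{lemma}\label{Laffine}
Let $R$ be a ring.
\begin{roenum}
\item If $R$ has global dimension $\leq d$, then $\D(R)=\Gen R{d+1}$.
\item If $R$ has weak global dimension $\leq d$, then
$\dperf R\subset\Gen R{d+1}$.
\item If $\dperf R$ is regular, then $R$ has finite weak global dimension.
\end{roenum}
\end{lemma}

\begin{proof}
Starting with any $F=F_0\in\D(R)$, choose triangles
$W_i\la F_i\la F_{i+1}\la$ in which $W_i$ is a coproduct of suspensions of $R$
and $H^*(W_i)\la H^*(F_i)$ is onto. Then $F_i\la F_{i+1}$ is zero in cohomology,
and the cohomology modules of $F_{i+1}$ are syzygies of those of $F_i$. By the
octahedral axiom the fiber of $F\la F_n$ lies in $\Gen Rn$. If $F\la F_n$
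vanishes then $F$ is a summand of this fiber, and so $F\in\Gen Rn$.

(i) The cohomology of $F_d$ is projective. Hence
$F_d\cong\coprod_k\T^{-k}H^k(F_d)$, and a map out of $F_d$ is determined by its
effect on cohomology. Therefore $F_d\la F_{d+1}$ vanishes.

(ii) Now the cohomology of $F_d$ is flat. The natural map
\[
H^*(E)\oo_RH^*(F_d)\la H^*(E\oo F_d)
\]
is then a map of homological functors of $E$. It is bijective on the
suspensions of $R$, hence on every perfect $E$. It follows that
$H^*(E\oo F_d)\la H^*(E\oo F_{d+1})$ is zero for perfect $E$. If $F$ is perfect
we may take $E$ to be its dual, and learn that
$\Hom(F,F_d)\la\Hom(F,F_{d+1})$ is zero. Thus $F\la F_{d+1}$ vanishes.

(iii) A strong generator lies in some $\gen Rm$, so $\dperf R=\gen Rn$ for some
$n>0$. Let $M,N$ be modules. For $F=N$ we can take the triangles above from a
free resolution, so that $F_i=\T^i\Omega^iN$ with $\Omega^iN$ the $i$th syzygy.

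The map $H^*(E\oo F_0)\la H^*(E\oo F_k)$ vanishes for $E\in\gen Rk$, by induction
on $k$. Indeed, take a triangle $E'\la E\la E''\la$ with $E'\in\gen R1$ and
$E''\in\gen R{k-1}$. After $k-1$ steps a class has zero image in
$H^*(E''\oo F_{k-1})$, so it comes from $H^*(E'\oo F_{k-1})$, and the next step
kills it.

For $k=n$ we obtain the vanishing for every perfect $E$. It then holds for
$E=M$, since a free resolution of $M$ is a filtered union of bounded complexes
of finite free modules. But in degree $-n$ our map is, up to sign, the composite
of the connecting homomorphisms
\[
\Tor_n(M,N)\la\Tor_{n-1}(M,\Omega N)\la\cdots\la\Tor_0(M,\Omega^nN),
\]
all of which are injective. Hence $\Tor_n(M,N)=0$.
\end{proof}

\section{Reduction to statements about $\Dqc(X)$}\label{Sunb}

Following \cite{Neeman21}, we will obtain Theorems~\ref{Tperf} and~\ref{Tcoh}
from versions in which infinite coproducts are allowed.

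\begin{theorem}\label{Tperfbig}
Let $X$ be a quasicompact, quasiseparated scheme, covered by spectra of rings
$R_i$ of finite weak global dimension. Then $\dperf X\subset\Gen Gn$ for some
perfect $G$ and some $n$. If the $R_i$ have finite global dimension, we can
arrange that $\Dqc(X)=\Gen Gn$.
\end{theorem}

\begin{theorem}\label{Tcohbig}
Under Hypothesis~\ref{Halt} we have $\Dqc(X)=\Gen Gn$ for some $G\in\dcoh(X)$
and some $n$.
\end{theorem}

The corresponding statements in \cite[\S2]{Neeman21} do not allow direct
summands, but this only costs a factor of two in $n$. By the Eilenberg swindle,
a summand of $E$ is the cone of an endomorphism of $\coprod_{i\geq0}E$.

One lemma removes the infinite coproducts in both cases. For compact objects it
goes back to \cite[\S2.2]{BVdB}; for coherent complexes compare
\cite[\S6]{Rouquier} and \cite[\S2]{Neeman21}.

\begin{lemma}\label{Lsmall}
Let $\cs=\dperf X$ with $X$ quasicompact and quasiseparated, or let
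$\cs=\dcoh(X)$ with $X$ noetherian. For $G\in\cs$ we have
$\cs\cap\Gen Gn=\gen Gn$.
\end{lemma}

\begin{proof}
For $E\in\cs$, the functor $\Hom(E,-)$ respects coproducts of families which are
uniformly bounded below. In the perfect case this is compactness. In the
coherent case induction with \eqref{EMV} reduces us to separated and then to
affine $X$, where $E$ is a bounded-above complex of finite free modules and the
assertion is clear.

The Lemma follows by applying the next claim to identity maps.
\begin{itemize}
\item Let $E\in\cs$ and let $F\in\Dqc(X)$ be bounded below. If
$\varphi:E\la F$ factors through an object of $\Gen Gn$, then it factors
through an object of $\gen Gn$.
\end{itemize}
We use induction on $n$, the case $n=0$ being trivial. Let $W$ be the coproduct
of the $\T^iG$, one for each nonzero map $\T^iG\la F$, and complete the evident
map to a triangle $W\stackrel w\la F\stackrel p\la F'\la$. As $G$ is bounded and
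$F$ is bounded below, the $\T^iG$ that occur are uniformly bounded below. In
particular $F'$ is bounded below. By construction $p$ kills every map to $F$
from an object of $\Gen G1$.

By assumption $\varphi$ factors through the middle term of a triangle
$M'\la M\la M''\la$, with $M'\in\Gen G1$ and $M''\in\Gen G{n-1}$. The composite
$M'\la M\la F\la F'$ vanishes, so $p\varphi$ factors through $M''$. By induction
$p\varphi$ factors as $E\la E'\la F'$ with $E'\in\gen G{n-1}$. Form the triangle
$D\stackrel a\la E\la E'\la$ in $\cs$. Since $p\varphi a=0$, the map $\varphi a$
lifts to $W$, and by the first paragraph it lifts to a map $b:D\la W_0$ into a
finite subcoproduct. Now $(\varphi,-w):E\oplus W_0\la F$ kills
$(a,b):D\la E\oplus W_0$, hence $\varphi$ factors through the cone $C$ of
$(a,b)$. The triangle $W_0\la C\la E'\la$ of \eqref{Epush} shows that
$C\in\gen Gn$.
\end{proof}

\begin{lemma}\label{Lreduce}
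Theorem~\ref{Tperfbig} implies Theorem~\ref{Tperf}, and Theorem~\ref{Tcohbig}
implies Theorem~\ref{Tcoh}.
\end{lemma}

\begin{proof}
Lemma~\ref{Lsmall} gives everything except (i)$\Longrightarrow$(ii) of
Theorem~\ref{Tperf}. So suppose $\dperf X=\gen Gn$, and let $U=\spec R$ be open
in $X$. By Reminder~\ref{RTT}(i) we have $\dperf U=\gen{G|_U}n$, and
Lemma~\ref{Laffine}(iii) applies.
\end{proof}

\section{From regular schemes to singular ones}\label{Salt}

In this section we assume Theorems~\ref{Tglue} and~\ref{Tperfbig}, and prove
Theorem~\ref{Tcohbig}. Nothing here is used in \S\ref{Stel} or \S\ref{Send}.

Theorem~\ref{Tglue} lets us work over a ring. There the following lemma
replaces the classification of thick tensor ideals used in
\cite[\S3]{Neeman21}. It is in the spirit of the annihilator arguments of
Iyengar and Takahashi~\cite{IT}. For other ways to descend along proper
surjections see \cite{Aoki,DL}.

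\begin{lemma}\label{Lsplit}
Let $S$ be a noetherian domain, let $Y\la\spec S$ be a proper surjection, and
put $B=\R\Gamma(Y,\co_Y)$. There are a nonzero $a\in S$ and a triangle
$B\la C\la S/aS\la$ in $\D(S)$, with $S$ a direct summand of $C$.
\end{lemma}

\begin{proof}
Let $k$ be the fraction field of $S$ and $u:S\la B$ the unit. The generic fiber
of $Y$ is nonempty, so $u\oo k$ is nonzero and has a left inverse in $\D(k)$. By
properness $B$ has bounded, finitely generated cohomology, whence
\[
\Hom_{\D(S)}(B,S)\oo_Sk\cong\Hom_{\D(k)}(B\oo k,k).
\]
Clearing denominators gives a map $v:B\la S$ with $a=vu\neq0$. Let $C$ be the
cone of $(a,u):S\la S\oplus B$. The triangle is \eqref{Epush}. The automorphism
$\left(\begin{smallmatrix}1&-v\\0&1\end{smallmatrix}\right)$ of $S\oplus B$
carries $(a,u)$ to $(0,u)$, and therefore $C\cong S\oplus\Cone(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tcohbig}]
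Suppose first that $X=\spec A$. Let $\cj\subset\D(A)$ consist of the objects $B$
such that $B\oo\D(A)\subset\Gen Gn$ for some $G\in\dcoh(X)$ and some $n$. Since
two $G$'s can be replaced by their direct sum, Reminder~\ref{Rformal}(i) shows
that $\cj$ is a thick subcategory. We must prove that $A\in\cj$.

A finite module has a finite filtration whose quotients are of the form $A/\p$,
with $\p$ a prime in its support. It is therefore enough to show that each
$S=A/\p$ lies in $\cj$. By noetherian induction we may assume this for all
strictly larger primes, and then $S/aS\in\cj$ for every nonzero $a\in S$.

Choose a proper surjection $Y\la\spec S$ as in Hypothesis~\ref{Halt}, and let
$f:Y\la X$ be the composite. Regular noetherian rings of finite dimension have
finite global dimension, so Theorem~\ref{Tperfbig} gives $\Dqc(Y)=\Gen Hn$ with
$H$ perfect. For every $F\in\D(A)$ we obtain
\[
\R f_*\co_Y\oo F\ \cong\ \R f_*\LL f^*F\ \in\ \Gen{\R f_*H}n,
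\]
and $\R f_*H\in\dcoh(X)$ because $f$ is proper. Thus $B=\R\Gamma(Y,\co_Y)$ lies
in $\cj$. Both outer terms of the triangle of Lemma~\ref{Lsplit} are now in
$\cj$, hence so is $S$.

Next let $X$ be general, with a finite affine open cover $\{U_i\}$. An integral
closed subscheme of $U_i$ is open in its closure in $X$, so $U_i$ inherits
Hypothesis~\ref{Halt}. By the affine case $\Dqc(U_i)=\Gen{G_i}{n_i}$ with
$G_i\in\dcoh(U_i)$. Extend each nonzero cohomology sheaf of each $G_i$ to a
coherent sheaf on $X$, see \cite[Exercise~II.5.15]{Hartshorne}, and let $G$ be
the direct sum of these finitely many sheaves. Each $G_i$ is a finite extension
of suspensions of its cohomology sheaves, so for large $n$ we have
$\Dqc(U_i)=\Gen{G|_{U_i}}n$ for all $i$. Theorem~\ref{Tglue} gives
$\Dqc(X)=\Gen{P\oo G}{cn}$, and $P\oo G$ belongs to $\dcoh(X)$.
\end{proof}

\begin{remark}\label{RAoki}
Let $X$ be any noetherian scheme, and assume only that each $\dcoh(U_i)$ has a
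strong generator $G_i$. With $G$ as in the last paragraph, Theorem~\ref{Tglue}
and Lemma~\ref{Lsmall} give $\dcoh(X)=\gen{P\oo G}{cn}$ for large $n$. Thus
regularity of $\dcoh(X)$ can be checked on an affine cover, as Lank~\cite{Lank}
showed for separated $X$. In particular the affine case of Aoki's
theorem~\cite{Aoki} implies that $\dcoh(X)$ is regular for every finite
dimensional, quasiexcellent noetherian scheme.
\end{remark}

\section{Extending the telescope}\label{Stel}

Throughout this section $X$ is quasicompact and quasiseparated, and
$h:U=\spec R\la X$ is the inclusion of an affine open set. For $f\in R$ we write
$L(f)$ for the complex $R\la R[1/f]$, in degrees $0$ and $1$.

\begin{lemma}\label{Ltel}
For every $f\in R$ there are a perfect complex $P$ on $X$ and an object
$T\in\Gen{P\oplus\co_X}2$ with $T|_U\cong L(f)$.
\end{lemma}

\begin{proof}
First we recall the telescope resolution of $L(f)$. View $R[x]$ as a free
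$R$--module, and define an $R$--linear endomorphism $\tau$ by
\[
\tau(1)=f,\qquad\qquad \tau(x^n)=fx^n-x^{n-1}\quad\text{for }n\geq1 .
\]
The square
\[
\begin{CD}
R[x] @>\tau>> R[x]\\
@V{p\,\mapsto\,p(0)}VV @VV{p\,\mapsto\,f^{-1}p(1/f)}V\\
R @>>> R[1/f]
\end{CD}
\]
commutes. The vertical maps are surjective, with kernels $xR[x]$ and
$(fx-1)R[x]$. On the kernels $\tau$ is the map $xq\mapsto(fx-1)q$, which is
bijective because $fx-1$ is not a zero divisor. Hence the top row is
quasi-isomorphic to $L(f)$.

Now apply Reminder~\ref{RTT}(ii) to $f:\co_X|_U\la\co_X|_U$. We obtain a perfect
complex $P$ and maps $s,t:P\la\co_X$, with $s|_U$ invertible and
$t|_U=f\circ s|_U$. Define
\[
\theta\ :\ \coprod_{n\geq0}P\la\coprod_{n\geq0}\co_X
\]
to be $\iota_nt-\iota_{n-1}s$ on the $n$th copy of $P$. Here $\iota_n$ is the
inclusion of the $n$th copy of $\co_X$, and $\iota_{-1}=0$. The fiber $T$ of
$\theta$ belongs to $\Gen{P\oplus\co_X}2$. On $U$ the map $\theta$ is the
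isomorphism $\coprod s|_U$ followed by $\tau$, and so $T|_U\cong L(f)$.
\end{proof}

\begin{prop}\label{Pkey}
Let $j:V\la X$ be the inclusion of a quasicompact open set with $X=U\cup V$, and
form the triangle
\[
Q\la\co_X\la\R j_*\co_V\la\T Q .
\]
Then $Q\cong\R h_*(Q|_U)$. Moreover there are a perfect complex $K$ and an
integer $m>0$ such that $Q$ and $\R j_*\co_V$ both lie in $\Gen Km$.
\end{prop}

\begin{proof}
Since $Q|_V=0$, the first assertion is the triangle \eqref{EMV} for $Q$.

The open set $U\cap V$ is quasicompact, hence is the union of the
$\spec{R[1/f_i]}$ for some $f_1,\ldots,f_k\in R$. The object $Q|_U$ is the fiber
of $R\la\R\Gamma(U\cap V,\co_X)$, and computing with the \v Cech complex gives
\[
Q|_U\ \cong\ L(f_1)\oo\cdots\oo L(f_k).
\]
For each $f_i$ choose $P_i$ and $T_i$ as in Lemma~\ref{Ltel}, and put
\[
T=\bigotimes_{i=1}^kT_i\,,\qquad\qquad K=\bigotimes_{i=1}^k(P_i\oplus\co_X).
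\]
Then $T|_U\cong Q|_U$, and $T\in\Gen K{2^k}$ by Reminder~\ref{Rformal}(iii).

Because $Q$ vanishes on $U\cap V$, so does $T$. The triangle \eqref{EMV} for $T$
therefore collapses to an isomorphism
\[
T\ \cong\ \R h_*(T|_U)\oplus\R j_*(T|_V)\ \cong\ Q\oplus\R j_*(T|_V).
\]
Hence $Q\in\Gen K{2^k}$. As $\co_X$ is a direct summand of $K$, the triangle
defining $Q$ puts $\R j_*\co_V$ in $\Gen K{2^k+1}$. Take $m=2^k+1$.
\end{proof}

\section{Proofs of Theorems~\ref{Tglue} and~\ref{Tperfbig}}\label{Send}

\begin{proof}[Proof of Theorem~\ref{Tglue}]
We use induction on $r$. For $r=1$ take $P=\co_X$ and $c=1$. For $r>1$ put
$U=U_r$ and $V=U_1\cup\cdots\cup U_{r-1}$, and let $h,j,Q,K,m$ be as in
Proposition~\ref{Pkey}. By induction the theorem holds on $V$, for some perfect
complex and some integer $c'$. Adding a direct summand to this perfect complex
does no harm, so by Reminder~\ref{RTT}(i) we may assume it is $P'|_V$ with
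$P'\in\dperf X$. We will show that
\[
P=K\oplus(K\oo P'),\qquad\qquad c=m(1+c')
\]
work for $X$. Let $F,G,n$ be such that $F|_{U_i}\in\Gen{G|_{U_i}}n$ for all $i$,
and consider the triangle
\[
Q\oo F\la F\la\R j_*\co_V\oo F\la\T Q\oo F .
\]
Each of the terms flanking $F$ is controlled by the projection formula and
Reminder~\ref{Rformal}(ii), as follows.

The functor $\R h_*(Q|_U\oo-)$ takes $F|_U$ to $Q\oo F$, and takes $G|_U$ to
$Q\oo G\in\Gen{K\oo G}m$. Since $F|_U\in\Gen{G|_U}n$ we get
\[
Q\oo F\in\Gen{K\oo G}{mn}.
\]
The functor $\R j_*$ takes $F|_V$ to $\R j_*\co_V\oo F$, and takes
$(P'\oo G)|_V$ to $\R j_*\co_V\oo P'\oo G\in\Gen{K\oo P'\oo G}m$. By induction
$F|_V\in\Gen{(P'\oo G)|_V}{c'n}$, and we get
\[
\R j_*\co_V\oo F\in\Gen{K\oo P'\oo G}{mc'n}.
\]
Both $K\oo G$ and $K\oo P'\oo G$ are summands of $P\oo G$, so the triangle gives
$F\in\Gen{P\oo G}{cn}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tperfbig}]
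We may assume that the cover by the $U_i=\spec{R_i}$ is finite. Let $P$ and $c$
be given by Theorem~\ref{Tglue}, which we apply with $G=\co_X$.

If $d$ bounds the weak global dimensions of the $R_i$ and $F$ is perfect, then
$F|_{U_i}\in\Gen{\co_{U_i}}{d+1}$ by Lemma~\ref{Laffine}(ii), and therefore
$F\in\Gen P{c(d+1)}$. If $d$ bounds the global dimensions, then
Lemma~\ref{Laffine}(i) yields the same conclusion for every $F\in\Dqc(X)$.
\end{proof}

\end{document}
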